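\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{No singularities at a minimum for the complex Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded weak solution of the complex Monge-Amp\`ere equation with smooth positive density is smooth near every strict local minimum. The solution is not assumed to be continuous, and no rate of growth away from the minimum is required. This characterizes the regular points by a condition analogous to strict convexity in the theory of Pogorelov and Caffarelli. The proof adapts a strategy of Sun-Zhang: the unknown solution serves as a model for complete K\"ahler metrics, to which comparison geometry applies. We also obtain an affine invariant Liouville theorem.
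\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$ be open, let $f$ be a smooth positive function on $\Omega$, and write $\omega_0=\ddb|z|^2$. By a \emph{solution} we mean a locally bounded plurisubharmonic function $u$ satisfying
\begin{equation}\label{e:MA}
\det(u_{i\bar j})=f,
\end{equation}
that is, $(\ddb u)^n=f\omega_0^n$ in the sense of Bedford-Taylor \cite{BT1,BT2}. We say that $u$ has a \emph{strict minimum} at $x$ if there is an $R>0$ such that
\[
\inf_{r\leqslant|z-x|<R}u(z)>u(x)\qquad\text{for all } r\in(0,R).
\]
For continuous $u$ this is the usual notion of a strict local minimum.

Solutions can be singular even when $f=1$, as B\l ocki's example $2|z_2|(1+|z_1|^2)$ shows \cite{Bl1}. The real Monge-Amp\`ere equation also has singular solutions, but there the work of Pogorelov \cite{Pog} and Caffarelli \cite{Caf} identifies the regular points: they are the points at which $u$ has a strict minimum after an affine function is subtracted. Collins-Mooney \cite{CM} pointed out that no analogous geometric criterion was known for \eqref{e:MA}. Our main result supplies one.

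\begin{theorem}[No singularities at a minimum]\label{t:main}
A solution $u$ is smooth in a neighborhood of $x$ if and only if there is a holomorphic function $P$ near $x$ such that $u-\re P$ has a strict minimum at $x$.
\end{theorem}

This follows from an a priori estimate, in which the minimum need not be isolated.

\begin{theorem}[Interior estimate]\label{t:estimate}
Let $A\geqslant1$, let $\Omega\subset B(0,A)$ be a pseudoconvex domain, and suppose $\|\log f\|_{C^3(\Omega)}\leqslant A$. Let $u$ be a solution such that
\begin{itemize}
\item $0\leqslant u\leqslant A$ on $\Omega$;
\item $u>1/A$ at every point within distance $1/A$ of $\p\Omega$.
\end{itemize}
There is an $\epsilon=\epsilon(n,A)>0$ such that, whenever $u(x)<\epsilon$, the function $u$ is smooth on $B(x,\epsilon)$ and satisfies there
\[
\epsilon\,\omega_0\leqslant\ddb u\leqslant\epsilon^{-1}\omega_0,\qquad |D^mu|\leqslant C_m\quad(m\geqslant0).
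\]
The constant $C_m$ depends only on $n$, $A$, $m$ and $\|f\|_{C^m(B(x,2\epsilon))}$.
\end{theorem}

Unlike Pogorelov's estimate, this one is confined to a neighborhood of the minimum. The restriction is necessary: Proposition \ref{p:example} shows that higher up in a relatively compact sublevel set there is not even a uniform modulus of continuity. For the Dirichlet problem we obtain the following, with no assumption on the boundary.

\begin{corollary}\label{c:Dirichlet}
Let $\Omega$ be bounded and let $u\in C(\overline\Omega)$ be a solution vanishing on $\p\Omega$. Then $u$ is smooth near its minimum set. This set is locally contained in a totally real submanifold, so its Hausdorff dimension is at most $n$.
\end{corollary}

Rescaling Theorem \ref{t:estimate} gives a rigidity result for entire solutions. By an ellipsoid $E$ we mean the image of the unit ball under an invertible complex affine map, and $2E$ is its concentric double.

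\begin{theorem}[Liouville theorem]\label{t:Liouville}
Let $u\geqslant0$ be a solution of $\det(u_{i\bar j})=1$ on $\C^n$. Suppose there are a constant $A$, numbers $h_j\to\infty$ and ellipsoids $E_j$ such that
\[
\{u<h_j\}\subset E_j\qquad\text{and}\qquad u\leqslant Ah_j\ \text{ on }2E_j.
\]
Then $u$ is a quadratic polynomial.
\end{theorem}

The closest earlier results are those of Chu-Liu \cite{CL} and Hu-Sheng \cite{HS}. Chu-Liu answered a question of Sz\'ekelyhidi by proving that an entire solution comparable to $1+|z|^2$ is quadratic. Hu-Sheng proved interior $C^2$ estimates and a Liouville theorem under a quadratic lower bound alone. Both works assume that $u$ grows at least quadratically. In Theorems \ref{t:main} and \ref{t:estimate} the growth away from the minimum may be arbitrarily degenerate. Theorem \ref{t:Liouville} likewise prescribes no growth rate, and it involves only one sequence of levels. It does require an upper bound, so it does not contain the Liouville theorem of \cite{HS}.

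\section{Outline of the proof}

\subsection{Regularity criteria}
Apart from the quadratic growth conditions just mentioned, the known criteria for interior regularity are of two kinds. Those of the first kind assume some differentiability. B\l ocki-Dinew \cite{BD} treat solutions in $W^{2,p}$ with $p>n(n-1)$. Deng-Hu-Huang-Liu-Sheng-Zhang \cite{DHH}, improving on Li-Li-Zhang \cite{LLZ}, treat solutions in $C^{1,\beta}$ with $\beta>1-2/n$. Such regularity is not automatic; see Wang-Wang \cite{WW}. Those of the second kind assume some convexity, either of the domain (B\l ocki \cite{Bl2}) or of the solution (Chen-Hu-Sheng \cite{CHS}). Minimum sets were studied by Dinew-Dinew \cite{DD} and Collins-Mooney \cite{CM}, with Caffarelli's theory as the model.

One may try to reduce a strict minimum to a quadratic one by touching $u$ from below with small paraboloids. This produces points of quadratic contact close to the minimum. However, the paraboloids flatten as these points approach the minimum, so the estimates degenerate, and nothing follows at the minimum itself.

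\subsection{Outline of the proof}
Suppose for the moment that $u$ is smooth and $f=1$, so that $\ddb u$ is Ricci-flat. If a geodesic ball of definite size around the minimum were known to be relatively compact, Theorem \ref{t:estimate} would follow from Yau's Schwarz lemma. This is why completeness is assumed in the Liouville theorem of Li-Sheng \cite{LS}. We have no lower bound on the distance to the boundary, so comparison geometry cannot be applied to $\ddb u$.

We follow the strategy by which Sun-Zhang \cite{SZ} ruled out semistable cones at infinity of complete Calabi-Yau manifolds. They use the unknown metric as the model in an auxiliary Monge-Amp\`ere problem and apply comparison geometry to its solution. Combined with an inequality in the opposite direction, this excludes a borderline behavior and yields a polynomial rate of convergence. Our auxiliary problem is
\begin{equation}\label{e:aux}
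\det\big((v_k)_{i\bar j}\big)=fe^{k(v_k-u)}\ \text{ in }\Omega,\qquad v_k\to+\infty\ \text{ at }\p\Omega.
\end{equation}
The metric $\omega_k=\ddb v_k$ is complete and has $\Ric\geqslant-Ck$, however degenerate $u$ may be. Equations of this form were used by Berman \cite{Ber} to approximate plurisubharmonic envelopes. The argument then has three steps.
\begin{enumerate}
\item By the maximum principle, a bound $v_k-u\leqslant a(u+n/k)$ passes from high levels of $u$ to low levels with the same $a$. The borderline behavior to be excluded is that the best $a$ stays away from zero. A gradient estimate on $(\Omega,\omega_k)$ shows that a strictly concave function of $v_k$ is still plurisubharmonic. Used as a barrier, this function lowers $a$ by a definite factor at each scale. Hence $v_k-u$ is $O(k^{-1-\beta})$ near the minimum for some $\beta>0$.
\item The Schwarz lemma gives only $\omega_0\leqslant Ck\,\omega_k$. With the rate from (1) we compare $\omega_{2k}$ to $\omega_k$ with a summable loss, and obtain $\omega_0\leqslant C\omega_k$ near the minimum.
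\item At the scale $k^{-1/2}$, the function $u$ is then close to a smooth solution, and Savin's small perturbation theorem \cite{Savin} applies.
\end{enumerate}
Step (1) is the main new point. Comparison with auxiliary smooth solutions also appears in \cite{LLZ,CL}, where they come from Dirichlet problems with regularized boundary data. Savin's theorem was applied to \eqref{e:MA} by Y. Wang \cite{Wang2}.

Section \ref{s:construction} constructs the metrics $\omega_k$. Section \ref{s:uniform} carries out steps (1) and (2), and Section \ref{s:proof} contains step (3) and the proofs of the results in the introduction. In Sections \ref{s:construction} and \ref{s:uniform}, and in Proposition \ref{p:apriori}, the letter $C$ stands for a constant depending only on $n$ and $A$, which may change from line to line. Laplacians are complex: $\Delta_\omega\varphi=\tr_\omega\ddb\varphi$.

\section{Construction of comparison metrics}\label{s:construction}

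In this section and the next we make the following assumption.
\begin{itemize}
\item[(H)] The hypotheses of Theorem \ref{t:estimate} hold, $\Omega$ is smoothly bounded and strictly pseudoconvex, and $u,f\in C^\infty(\overline\Omega)$.
\end{itemize}
Put $\delta=1/A$ and $K_h=\{u\leqslant h\}$. For $h\leqslant\delta$ the set $K_h$ is compact and lies at distance greater than $\delta$ from $\p\Omega$.

\subsection{Complete metrics modeled on the solution}
Let $\rho$ be a defining function of $\Omega$ that is strictly plurisubharmonic near $\overline\Omega$. Put $\phi=-\log(-\rho)$ and $\omega_\phi=\ddb\phi$. Then
\[
|\p\phi|_{\omega_\phi}\leqslant1,\qquad \omega_\phi\geqslant(-\rho)^{-1}\ddb\rho,\qquad \det(\phi_{i\bar j})=Je^{(n+1)\phi},
\]
where $J$ is smooth and positive on $\overline\Omega$. We use the following existence theorem.

\begin{theorem}[Cheng-Yau {\cite[Section 4]{CY2}}]\label{t:CY}
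For every $F\in C^\infty(\overline\Omega)$ there is a $\chi\in C^\infty(\Omega)$ with
\[
(\omega_\phi+\ddb\chi)^n=e^{(n+1)\chi+F}\omega_\phi^n,
\]
such that $\chi$ and $|\p\chi|_{\omega_\phi}$ are bounded and $\omega_\phi+\ddb\chi$ is uniformly equivalent to $\omega_\phi$.
\end{theorem}

For real $k\geqslant1$ take $e^F=(\frac{k}{n+1})^nfe^{-ku}/J$. Then $v_k=\frac{n+1}{k}(\phi+\chi)$ solves \eqref{e:aux}. Set
\[
\omega_k=\ddb v_k,\qquad \Delta_k=\Delta_{\omega_k},\qquad S_k=\tr_{\omega_k}\omega_0,\qquad w_k=v_k-u.
\]
The functions $v_k-\frac{n+1}{k}\phi$ and $|\p v_k|_{\omega_k}$ are bounded, and $S_k\to0$ at $\p\Omega$. These facts are not uniform in $u$ or $k$. We use them only to know that certain maxima are attained.

\begin{lemma}\label{l:basic}
We have $0\leqslant w_{k'}\leqslant w_k$ on $\Omega$ whenever $k'\geqslant k\geqslant1$. Moreover $w_1\leqslant C$ on $K_\delta$.
\end{lemma}
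\begin{proof}
If the difference $v-v'$ of two smooth plurisubharmonic functions has an interior maximum, then $\det(v_{i\bar j})\leqslant\det(v'_{i\bar j})$ at that point.

The function $u-v_k$ tends to $-\infty$ at $\p\Omega$, and at its maximum $f\leqslant fe^{kw_k}$. So $w_k\geqslant0$. For $k'>k$ the function $v_{k'}-v_k$ also tends to $-\infty$, and at its maximum $k'w_{k'}\leqslant kw_k\leqslant k'w_k$. So $w_{k'}\leqslant w_k$.

For $x\in K_\delta$ let $r=\delta/2$ and $b=-(n+1)\log(1-|z-x|^2/r^2)$ on $B(x,r)$. Then $\det(b_{i\bar j})=(\frac{n+1}{r^2})^ne^b$. At the maximum of $v_1-b$ on $B(x,r)$ we get
\[
v_1-b\leqslant u-\log f+n\log\tfrac{n+1}{r^2}\leqslant C.
\]
Since $b(x)=0$ and $u\geqslant0$, this gives $w_1(x)\leqslant C$.
\end{proof}

\subsection{Schwarz lemma and gradient estimate}
The next two propositions are versions of estimates of Yau \cite{Yau} and Cheng-Yau \cite{CY1}. A gradient estimate of the same form for K\"ahler potentials is used in \cite[Lemma 2.1]{LS}.

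\begin{proposition}\label{p:Schwarz}
For all $k\geqslant1$ the following hold on $\Omega$:
\[
S_k\leqslant Ck,\qquad \Ric(\omega_k)\geqslant-Ck\,\omega_k,\qquad \Delta_k\log S_k\geqslant-Ck.
\]
\end{proposition}
\begin{proof}
By \eqref{e:aux} and the plurisubharmonicity of $u$,
\begin{equation}\label{e:Ric}
\Ric(\omega_k)=-k\omega_k+k\ddb u-\ddb\log f\geqslant-k\omega_k-C_1\omega_0,
\end{equation}
with $C_1=C_1(n,A)$. Since $\omega_0$ is flat, the Chern-Lu inequality gives
\begin{equation}\label{e:CL}
\Delta_k\log S_k\geqslant-k-C_1S_k.
\end{equation}
So $Q=\log S_k+(C_1+1)|z|^2$ satisfies $\Delta_kQ\geqslant S_k-k$. As $Q\to-\infty$ at $\p\Omega$, it has an interior maximum, where $S_k\leqslant k$. Therefore $S_k\leqslant ke^{(C_1+1)A^2}$ everywhere. The other two statements now follow from \eqref{e:Ric} and \eqref{e:CL}, because $\omega_0\leqslant S_k\omega_k$.
\end{proof}

\begin{proposition}\label{p:gradient}
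There is a $c=c(n,A)\in(0,1]$ such that for all $k\geqslant1$,
\begin{equation}\label{e:gradient}
|\p v_k|^2_{\omega_k}\leqslant c^{-1}k\,(v_k+1/k)^2.
\end{equation}
Consequently $kv_k+c\log(1+kv_k)$ is plurisubharmonic on $\Omega$.
\end{proposition}
\begin{proof}
Write $v=v_k$, $N=|\p v|^2_{\omega_k}$ and $q=v+1/k$. Note that $q\geqslant1/k$, since $v\geqslant u\geqslant0$. The function $N/q^2$ tends to zero at $\p\Omega$, so it has a positive interior maximum. We compute at this point with covariant derivatives in a unitary frame for $\omega_k$, so that $v_{i\bar j}=\delta_{ij}$.

The first derivative condition reads $N_l=v_{il}v_{\bar i}+v_l=2Nv_l/q$. By Cauchy-Schwarz, $\sum|v_{il}|^2\geqslant(2N/q-1)^2$. Since $\Delta_kv=n$ is constant, the Bochner formula and Proposition \ref{p:Schwarz} give $\Delta_kN\geqslant\sum|v_{il}|^2+n-CkN$. Hence
\[
\Delta_k\log N\geqslant\frac{(2N/q-1)^2}{N}-Ck-\frac{4N}{q^2}\geqslant-\frac4q-Ck,
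\]
and
\[
0\geqslant\Delta_k(\log N-2\log q)\geqslant\frac{2N}{q^2}-\frac{2n+4}{q}-Ck.
\]
So $N/q^2\leqslant Ck$ at the maximum, which proves \eqref{e:gradient}.

For $y=kv_k$, the estimate says that $c\ii\,\p y\wedge\bp y\leqslant(1+y)^2\ddb y$. Thus
\[
\ddb\big(y+c\log(1+y)\big)\geqslant\ddb y-c\,\frac{\ii\,\p y\wedge\bp y}{(1+y)^2}\geqslant0.\qedhere
\]
\end{proof}

\section{Uniform estimates near the minimum}\label{s:uniform}

\subsection{A polynomial rate of approximation}
In this subsection $\Delta$ is the Laplacian of $\ddb u$. We have $\Delta u=n$, and $\Delta\varphi\geqslant0$ for every smooth plurisubharmonic $\varphi$. No bound on the ellipticity of $\Delta$ will be used.

\begin{lemma}\label{l:max}
Let $h\leqslant\delta$ and $k\geqslant1$. Suppose $\Phi$ is smooth, $\Delta\Phi\leqslant k\Phi$ on $K_h$, and $w_k\leqslant\Phi$ on $\{u=h\}$. Then $w_k\leqslant\Phi$ on $K_h$. In particular, if $a\geqslant0$ and $w_k\leqslant au$ on $\{u=h\}$, then $w_k\leqslant a(u+n/k)$ on $K_h$.
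\end{lemma}
\begin{proof}
By \eqref{e:aux} and the inequality between arithmetic and geometric means,
\[
\Delta w_k\geqslant ne^{kw_k/n}-n\geqslant kw_k.
\]
So $w_k-\Phi$ cannot have a positive maximum at a point where $u<h$. For the last statement take $\Phi=a(u+n/k)$.
\end{proof}

By Lemma \ref{l:basic} there is an $a_0=a_0(n,A)\geqslant1$ such that
\begin{equation}\label{e:a0}
w_k\leqslant a_0\delta\quad\text{on }K_\delta,\quad\text{for all }k\geqslant1.
\end{equation}
The following improvement is the key step.

\begin{proposition}\label{p:improve}
There are $\theta\in(0,1/2]$ and $\Lambda\geqslant2$, depending only on $n$ and $A$, with the following property. If $0<a\leqslant a_0$, $k\geqslant\Lambda/\delta$ and
\[
w_k\leqslant a\Big(u+\frac nk\Big)\quad\text{on }K_{\Lambda/k},
\]
then
\[
w_{\Lambda k}\leqslant(1-\theta)\,a\Big(u+\frac n{\Lambda k}\Big)\quad\text{on }K_{1/k}.
\]
\end{proposition}
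\begin{proof}
Let $c$ be as in Proposition \ref{p:gradient}. First choose $L\geqslant1$, and then $\Lambda$, so that
\begin{equation}\label{e:choices}
c\log\frac{1+L}{1+a_0n}\geqslant a_0n+3,\qquad L\Big(\sigma+\frac{5n(1+a_0)}{\Lambda}\Big)\leqslant1,
\end{equation}
where $\sigma=\Lambda^{-1}\log(1+(1+a_0)\Lambda)$. In particular $\sigma\leqslant1$ and $\Lambda\geqslant\max(2,n,L)$. Put
\[
t=ku,\qquad y=kv_k,\qquad G=kw_{\Lambda k},\qquad W=(1+a)t+an,\qquad s=\frac a{1+a_0}\leqslant1.
\]
We work on $K_{\Lambda/k}=\{t\leqslant\Lambda\}$. By the hypothesis and Lemma \ref{l:basic},
\begin{equation}\label{e:order}
0\leqslant G\leqslant y-t,\qquad y\leqslant W.
\end{equation}

\medskip
\textbf{Step 1.} We construct a barrier. Define
\[
H=W-y-c\log\frac{1+y}{1+an}+\sigma t,\qquad \Phi=a\Big(1+\frac n\Lambda\Big)t+sH.
\]
Since $y+c\log(1+y)$ is plurisubharmonic, $k^{-1}\Delta H\leqslant n(1+a+\sigma)$. Therefore
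\[
k^{-1}\Delta\Phi\leqslant2an+sn(1+a_0)+sn\leqslant4an.
\]
From $y\leqslant W$ and $c\leqslant1$ we get
\[
H\geqslant\sigma t-c\log\frac{1+W}{1+an}\geqslant\sigma t-\log\big(1+(1+a_0)t\big).
\]
This has two consequences. First, $H\geqslant-(1+a_0)t$, so $\Phi\geqslant0$. Second, $H\geqslant0$ on $\{t=\Lambda\}$, so $\Phi\geqslant a(\Lambda+n)\geqslant G$ there by \eqref{e:order}. We may thus apply Lemma \ref{l:max} to $w_{\Lambda k}$ and the function $k^{-1}(\Phi+4an/\Lambda)$. The result is
\begin{equation}\label{e:barrier}
G\leqslant a\Big(1+\frac n\Lambda\Big)t+sH+\frac{4an}\Lambda\quad\text{on }\{t\leqslant\Lambda\}.
\end{equation}

\medskip
\textbf{Step 2.} We evaluate on the level set $\{t=L\}$. By \eqref{e:order} we have $W-y\leqslant aL+an-G$ and $y\geqslant L$ there. The first condition in \eqref{e:choices} then gives
\[
H\leqslant aL-G-3+\sigma L.
\]
Insert this into \eqref{e:barrier}. Using $a=s(1+a_0)$ and the second condition in \eqref{e:choices}, we find
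\[
(1+s)G\leqslant(1+s)aL+s\Big(\sigma L+\frac{5n(1+a_0)L}\Lambda-3\Big)\leqslant(1+s)aL-2s.
\]
Hence $G\leqslant aL-s=(1-\theta)aL$, where $\theta=1/((1+a_0)L)$. In other words, $w_{\Lambda k}\leqslant(1-\theta)au$ on $\{u=L/k\}$. By Lemma \ref{l:max} the desired inequality holds on $K_{L/k}$, which contains $K_{1/k}$.
\end{proof}

\begin{corollary}\label{c:rate}
There is an $\alpha=\alpha(n,A)\in(0,1]$ such that
\[
0\leqslant w_k\leqslant Ch^{1+\alpha}\quad\text{on }K_h,\qquad\text{whenever }0<h\leqslant\delta\text{ and }k\geqslant\Lambda/h.
\]
\end{corollary}
\begin{proof}
Let $h_m=\delta\Lambda^{-m}$ and $k_m=\Lambda/h_m$, and define $\alpha$ by $\Lambda^{-\alpha}=1-\theta$. We have
\[
w_{k_m}\leqslant(1-\theta)^ma_0\,(u+n/k_m)\quad\text{on }K_{h_m}
\]
for all $m\geqslant0$. Indeed, the case $m=0$ follows from \eqref{e:a0} and Lemma \ref{l:max}, and Proposition \ref{p:improve} is the inductive step. So $w_{k_m}\leqslant Ch_m^{1+\alpha}$ on $K_{h_m}$. Given $h$, choose $m$ with $h_{m+1}<h\leqslant h_m$. Then $K_h\subset K_{h_m}$ and $k\geqslant k_m$, and we conclude by Lemma \ref{l:basic}.
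\end{proof}

\subsection{Comparison of consecutive scales}
Let $D_k=K_h$ with $h=k^{-1+\alpha/4}$. We have $(1-\alpha/4)(1+\alpha)\geqslant1+\alpha/2$. So by Corollary \ref{c:rate}, for all $k$ larger than a constant depending on $n$ and $A$,
\begin{equation}\label{e:close}
0\leqslant w_{2k}\leqslant w_k\leqslant Ck^{-1-\alpha/2}\quad\text{on }D_k.
\end{equation}

\begin{proposition}\label{p:uniform}
There is a $j_0=j_0(n,A)$ such that for every $k=2^j$ with $j\geqslant j_0$,
\[
S_k\leqslant Ce^{ku}\quad\text{on }D_k.
\]
\end{proposition}
\begin{proof}
Let $M_k\geqslant0$ be the smallest nonnegative number such that $\log S_k-ku\leqslant M_k$ on $D_k$. We claim that for all large $k$,
\begin{equation}\label{e:recursion}
M_{2k}\leqslant M_k+Ck^{-\alpha/8}.
\end{equation}
This suffices, since the errors are summable over $k=2^j$ and $M_k\leqslant C+\log k$ at the first step by Proposition \ref{p:Schwarz}.

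To prove the claim we may assume that $D_k$ is nonempty. Consider
\[
Q=\log S_{2k}+k^{1+\alpha/4}(v_k-v_{2k})-2kv_{2k}.
\]
By \eqref{e:close},
\begin{equation}\label{e:Q}
\big|Q-(\log S_{2k}-2ku)\big|\leqslant Ck^{-\alpha/4}\quad\text{on }D_k.
\end{equation}
As $D_{2k}\subset D_k$, it is enough to show that $Q\leqslant M_k+Ck^{-\alpha/8}$ at a point $p$ where $Q$ attains its maximum over $D_k$.

If $u(p)=k^{-1+\alpha/4}$, then \eqref{e:Q} and Proposition \ref{p:Schwarz} give $Q(p)\leqslant C+\log k-2k^{\alpha/4}$, which is negative for large $k$.

Otherwise $p$ is an interior point of $D_k$. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\omega_k$ with respect to $\omega_{2k}$ at $p$. By Proposition \ref{p:Schwarz},
\[
0\geqslant\Delta_{2k}Q\geqslant-Ck+k^{1+\alpha/4}\Big(\sum_i\lambda_i-n\Big).
\]
On the other hand, \eqref{e:aux} and \eqref{e:close} give
\[
\sum_i\log\lambda_i=kw_k-2kw_{2k}\geqslant-Ck^{-\alpha/2}.
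\]
Together these yield $\sum_i(\lambda_i-1-\log\lambda_i)\leqslant Ck^{-\alpha/4}$. Every term of this sum is nonnegative, so $\lambda_i\leqslant1+Ck^{-\alpha/8}$ for each $i$. It follows that $S_{2k}(p)\leqslant(1+Ck^{-\alpha/8})S_k(p)$. Using \eqref{e:Q} and $u\geqslant0$, we obtain
\[
Q(p)\leqslant\log S_k(p)-ku(p)+Ck^{-\alpha/8}\leqslant M_k+Ck^{-\alpha/8}.\qedhere
\]
\end{proof}

\section{Proof of the main results}\label{s:proof}

We need three known results.
\begin{enumerate}
\item[(a)] (Caffarelli-Kohn-Nirenberg-Spruck \cite{CKNS}.) On a smoothly bounded strictly pseudoconvex domain, with smooth boundary data and with $f$ smooth and positive on the closure, the Dirichlet problem for \eqref{e:MA} has a solution that is smooth up to the boundary.
\item[(b)] (Evans-Krylov theory in the form of Y. Wang \cite{Wang1}, followed by Schauder theory.) A continuous solution with bounded Euclidean Laplacian is smooth. Its interior derivatives are estimated in terms of bounds for $u$, its Laplacian, and $\log f$ with its derivatives.
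\item[(c)] (Savin \cite[Theorem 1.1]{Savin}.) Let $F(X,x)$ be nondecreasing in the real symmetric matrix $X$, for $x$ in a ball $B_r$, with $F(0,x)=0$. Suppose that on $\{|X|\leqslant\tau\}\times B_r$ it is uniformly elliptic and bounded in $C^2$. Then there is an $\eta>0$, depending only on the dimension, $r$, $\tau$ and these bounds, such that every viscosity solution of $F(D^2\varphi,x)=0$ with $|\varphi|\leqslant\eta$ is $C^2$ and satisfies $|D^2\varphi|\leqslant\tau$ on $B_{r/2}$.
\end{enumerate}

\begin{proposition}\label{p:apriori}
There is an $\epsilon_1=\epsilon_1(n,A)\in(0,\delta)$ such that, under the assumption \textup{(H)}, we have $|D^2u|\leqslant\epsilon_1^{-1}$ on $B(x,\epsilon_1)$ whenever $u(x)\leqslant\epsilon_1$.
\end{proposition}
\begin{proof}
Suppose not. Then for every large $j$, writing $k=2^j$, there are $(\Omega_j,u_j,f_j)$ satisfying (H) and a point $x_j$ with $u_j(x_j)\leqslant1/k$ such that the function
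\[
\tilde u_j(z)=k\,u_j(x_j+k^{-1/2}z)
\]
has $\sup_{B_{1/j}}|D^2\tilde u_j|>j$. Let $\tilde v_j$ be the same rescaling of the function $v_k$ associated with $u_j$, and let $\tilde f_j(z)=f_j(x_j+k^{-1/2}z)$. These functions are defined for $|z|<\delta\sqrt k$.

For large $j$, points with $\tilde u_j\leqslant3$ correspond to points of $D_k$. At such points \eqref{e:close} gives
\begin{equation}\label{e:rescaled}
0\leqslant\tilde v_j-\tilde u_j\leqslant Ck^{-\alpha/2}.
\end{equation}
In particular $\tilde v_j(0)\leqslant2$. Now consider a point where $\tilde v_j\leqslant3$, and hence $\tilde u_j\leqslant3$. There Proposition \ref{p:uniform} bounds $\ddb\tilde v_j$ from below, while \eqref{e:aux} and \eqref{e:rescaled} bound its determinant from above. Therefore
\[
C^{-1}\omega_0\leqslant\ddb\tilde v_j\leqslant C\omega_0\quad\text{wherever }\tilde v_j\leqslant3.
\]
By \eqref{e:gradient}, the Euclidean gradient of $\tilde v_j$ is also at most $C$ on this set. Integrating along segments from the origin, we find an $r=r(n,A)>0$ such that $\tilde v_j\leqslant3$ on $B_{2r}$.

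After passing to a subsequence, $\tilde v_j$ converges uniformly on $B_{2r}$ to a plurisubharmonic function $U$ with bounded Laplacian, and $\tilde f_j$ converges in $C^3(B_{2r})$ to a constant $\lambda>0$. By \eqref{e:rescaled}, $\tilde u_j\to U$ uniformly as well. So $\det(U_{i\bar l})=\lambda$, and $U$ is smooth by (b).

By the implicit function theorem, for large $j$ there are solutions $\psi_j$ on $\overline B_r$ with density $\tilde f_j$ and boundary values $U$, such that $\psi_j\to U$ in $C^{4,1/2}(\overline B_r)$. For a real symmetric $X$, let $X^{\C}$ be the complex Hessian of a function with real Hessian $X$. Define
\[
F_j(X,x)=\det\big((\psi_j)_{i\bar l}(x)+X^{\C}_{i\bar l}\big)-\tilde f_j(x)
\]
when the matrix in parentheses is nonnegative, and $F_j(X,x)=-\tilde f_j(x)$ otherwise. These operators satisfy the hypotheses of (c) with constants independent of $j$. The function $\tilde u_j-\psi_j$ solves $F_j=0$ and tends to zero uniformly. Hence $D^2\tilde u_j$ is bounded on $B_{r/2}$ independently of $j$, which is a contradiction.
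\end{proof}

\begin{proof}[Proof of Theorem \ref{t:estimate}]
Since $\Omega$ is pseudoconvex, there is a smoothly bounded strictly pseudoconvex domain $\Omega'\Subset\Omega$ containing all points at distance at least $1/(2A)$ from $\p\Omega$. Convolution gives smooth functions $\varphi_j\leqslant A$ decreasing to $u$ on $\p\Omega'$. Let $U_j\in C^\infty(\overline{\Omega'})$ be the solution with boundary values $\varphi_j$ given by (a). By the comparison principle \cite{BT2}, $u\leqslant U_{j+1}\leqslant U_j\leqslant A$. The limit $U$ is a solution on $\Omega'$.

We check that $U=u$. We have $U\geqslant u$, and $\limsup_{z\to\zeta}U(z)\leqslant u(\zeta)$ for $\zeta\in\p\Omega'$. So the function $\hat u$ equal to $U$ on $\Omega'$ and to $u$ elsewhere is plurisubharmonic on $\Omega$. Choose $\Omega'\Subset\Omega''\Subset\Omega$. Since $\hat u=u$ near $\p\Omega''$, their Monge-Amp\`ere measures have the same total mass on $\Omega''$. These measures agree off $\p\Omega'$, and that of $u$ does not charge $\p\Omega'$. So they agree everywhere, and $\hat u=u$ by the comparison principle.

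Each $U_j$ satisfies (H) on $\Omega'$ with $2A$ in place of $A$. Let $\epsilon_1=\epsilon_1(n,2A)$. If $u(x)<\epsilon_1$, then $x\in\Omega'$ and $U_j(x)<\epsilon_1$ for all large $j$. Proposition \ref{p:apriori} bounds $D^2U_j$ on $B(x,\epsilon_1)$. The equation then bounds $\ddb U_j$ from below, and (b) bounds all derivatives on a smaller ball. Letting $j\to\infty$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose $u-\re P$ has a strict minimum at $x$. Subtracting its value at $x$ gives a nonnegative bounded solution on a small ball $B(x,R)$. It vanishes at $x$ and is bounded below by a positive constant outside $B(x,R/2)$. So Theorem \ref{t:estimate} applies on this ball for $A$ large.

Conversely, if $u$ is smooth near $x$, then $(u_{i\bar j}(x))$ is positive definite. We take $\re P$ to be the pluriharmonic part of the second order Taylor polynomial of $u$ at $x$.
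\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Dirichlet}]
Let $x$ be a minimum point and $m=u(x)<0$. The component of $\{u<m/2\}$ containing $x$ is pseudoconvex and relatively compact in $\Omega$. By uniform continuity, Theorem \ref{t:estimate} applies to $u-m$ on it, so $u$ is smooth near $x$.

The real Hessian $D^2u(x)$ is nonnegative. Its kernel $T$ contains no complex line, because $\ddb u>0$. The derivatives of $u$ in the directions of $T^\perp$ vanish on the minimum set, and near $x$ they cut out a submanifold with tangent space $T$ at $x$. This submanifold is totally real near $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Liouville}]
Let $T_j$ be a complex affine map taking $B_1$ to $E_j$, with linear part $L_j$, and put $u_j=h_j^{-1}u\circ T_j$. This is a solution with constant density, which we write as $\mu_j^n$. It satisfies $0\leqslant u_j\leqslant A$ on $B_2$ and $u_j\geqslant1$ outside $B_1$. By the comparison principle,
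\[
1+\mu_j(|z|^2-4)\leqslant u_j\leqslant A+\mu_j(|z|^2-4)\quad\text{on }B_2.
\]
Fix any $x\in\C^n$ and let $x_j=T_j^{-1}(x)$. Then $u_j(x_j)\to0$, so $x_j\in B_1$ for large $j$. The two inequalities give $1/8\leqslant\mu_j\leqslant A/4$ for large $j$.

Theorem \ref{t:estimate} therefore applies to $u_j$ on $B_2$ with constants independent of $j$. It shows that $u$ is smooth near $x$, and that $\ddb u_j\geqslant\epsilon\,\omega_0$ and $|D^3u_j|\leqslant C_3$ at $x_j$. The first bound implies $|L_j^{-1}|\leqslant C_xh_j^{-1/2}$, where $C_x$ depends on $\ddb u(x)$ but not on $j$. The second then gives
\[
|D^3u(x)|\leqslant C_3h_j|L_j^{-1}|^3\leqslant C_3C_x^3h_j^{-1/2}\to0.
\]
As $x$ is arbitrary, $u$ is a quadratic polynomial.
\end{proof}

\section{Discussions}

We first show that Theorem \ref{t:estimate} does not extend to the whole of a relatively compact sublevel set.

\begin{proposition}\label{p:example}
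There are uniformly bounded continuous solutions $u_N$ of $\det(u_{i\bar j})=1$ on the unit ball $B\subset\C^2$, and points $x_N\to x\in B$, such that for all large $N$
\[
u_N\geqslant0.045\ \text{ on }\{|z|^2\geqslant0.96\},\qquad u_N(x)\leqslant0.04,\qquad u_N(x_N)\geqslant0.09.
\]
\end{proposition}
\begin{proof}
Let $\tau=1/10$ and
\[
\varphi_N=|z|^2+\tfrac2N\log|z_2|,\qquad \psi=2|z_2|(1+|z_1|^2)+\tau(|z_1|^2-\tfrac12).
\]
Both are subsolutions, the first away from $\{z_2=0\}$. On $\{|z_2|\leqslant\tau/16\}$ we have $\psi\leqslant|z|^2-\tau/4$. For large $N$ we have $\varphi_N>|z|^2-\tau/4$ on $\{|z_2|\geqslant\tau/16\}$. So the function $b_N$ equal to $\max(\varphi_N,\psi)$ on the first set and to $\varphi_N$ on the second is a continuous subsolution, and $-\tau/2\leqslant b_N\leqslant|z|^2$.

Let $u_N$ be the continuous solution with boundary values $b_N$ \cite{BT1}. Then $b_N\leqslant u_N\leqslant|z|^2$. The first assertion follows from $u_N\geqslant b_N$, and so does the third, with $x_N=(\sqrt\tau,e^{-N/200})$.

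The subharmonic function $u_N(\cdot,0)$ equals $\tau/2$ on $|z_1|=1$ and is at most $\tau^4$ on $|z_1|=\tau^2$. By the three circles theorem, its value at $x=(\sqrt\tau,0)$ is at most $\frac38\tau+\frac14\tau^4<0.04$.
\end{proof}

In this example the solution drops on a very thin neighborhood of a complex line. Proposition \ref{p:improve} can be read as saying that such a drop must fade, relative to the height of $u$, as one descends to the minimum.

The upper bound $u\leqslant A$ entered our proof only through the initial estimate \eqref{e:a0} and the final interior estimates. In the real case convexity makes such a bound unnecessary, and we do not know whether it is needed here.

\begin{question}
Is the constant $\epsilon$ in Theorem \ref{t:estimate} independent of $\sup_\Omega u$?
\end{question}

Theorem \ref{t:main} tests $u$ from below by pluriharmonic functions. It also covers any point where $u$ is touched from below by a smooth strictly plurisubharmonic function, as one sees from the Taylor expansion of the latter. For rough test functions our argument does not apply, because the gradient estimate \eqref{e:gradient} is lost when such a function is subtracted from $v_k$.

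\begin{question}
Let $u$ be a continuous solution and let $\psi$ be a continuous plurisubharmonic function, such that $u-\psi$ has a strict minimum at $x$. Is $u$ smooth near $x$?
\end{question}

Finally, the proof of Proposition \ref{p:improve} makes no use of the coordinates of $\C^n$. It needs only complete solutions of \eqref{e:aux} with a lower Ricci bound, together with \eqref{e:a0}. It would be interesting to know whether it can be used to study local Calabi-Yau potentials at a log terminal singularity, where the flat limit found in Section \ref{s:proof} should be replaced by a Calabi-Yau cone.

\end{document}
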